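\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{On the geometry of high-dimensional\\ percolation clusters conditioned by their mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For critical percolation under the triangle condition, we find inside the cluster of the origin a forest of small subclusters which can be attached or detached independently. It follows that the law of the backbone of the cluster depends smoothly on its mass. We then prove an invariance principle for the cluster conditioned to have exactly $n$ vertices. In high dimensions it converges, as an embedded metric measure space, to the continuum random tree with its Brownian embedding. In particular, its mass distribution converges to the integrated super-Brownian excursion. This is the conjecture of Hara and Slade in its original form. The proof builds on a recent theorem of Blanc-Renaudie and Hutchcroft, in which the mass is only conditioned to be at least $n$.
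\end{abstract}

\section{Introduction}

This paper determines the scaling limit of a critical percolation cluster in high dimensions when its number of vertices is prescribed exactly.

Let $\C$ be the cluster of the origin for critical bond percolation on $\Z^d$. We call its number of vertices $|\C|$ its mass. Above dimension six, $\C$ should resemble a critical Galton--Watson tree placed in space by a branching random walk. Several aspects of this picture are classical when the lace expansion converges \cite{HS90,FH}. The tail of the mass has order $n^{-1/2}$ \cite{BA}, and balls for the intrinsic distance grow as in a critical tree \cite{KN}.

The corresponding continuous object is Aldous' continuum random tree \cite{Al1}, mapped into $\R^d$ by a Brownian motion indexed by the tree. The image of its mass measure is the integrated super-Brownian excursion, or ISE \cite{Al2}. Hara and Slade conjectured that for $d>6$ the cluster, conditioned on $|\C|=n$ and scaled in space by a multiple of $n^{-1/4}$, converges to ISE; see Section 1.2 of \cite{HS1}. For the nearest-neighbour model in very high dimension, they obtained in \cite{HS2} the asymptotics of $\p(|\C|=n)$ and of the two- and three-point functions at fixed mass. Their method is a lace expansion in a complex magnetic field. It did not give convergence in law, and it did not cover the spread-out models in all dimensions $d>6$.

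Much progress was made in 2026. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} proved the convergence of the $k$-point functions. Blanc-Renaudie and Hutchcroft \cite{BH} established the conjectured limit, including the intrinsic metric, for the cluster conditioned to be large. Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK} proved the convergence of the range. These results allow one to condition on $|\C|\ge n$, or on $n\le|\C|\le(1+\eta)n$ for a fixed $\eta>0$, as is done in \cite{GHL,RW}. Under either conditioning the event $|\C|=n$ has vanishing probability, so weak convergence gives no information about it. To our knowledge, the statement at exact mass has remained open.

For Galton--Watson forests, Chaumont and Pardo \cite{CP} pass from the unconditioned invariance principle to the conditioned one as follows. After part of the forest has been explored, what remains is again a forest with many trees, and its mass obeys a local limit theorem. Fixing the total mass therefore reweights the explored part by a continuous density. They also recover the conditioned limit by rescaling an unconditioned forest of random mass. We follow this strategy. The obstacle is that the subclusters hanging from an explored part of $\C$ are neither independent nor identically distributed: they block each other and they merge.

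Our first aim is to show that, nevertheless, a large cluster contains at every scale a forest of subclusters whose presence is decided by independent trials. Theorem \ref{smooth} then states that the joint law of the mass and of the backbone spanned by finitely many uniform vertices is smooth in the mass variable. It needs only classical consequences of the triangle condition, and no expansion. Smoothing a cluster size by conditionally independent contributions is an older idea. J\'arai \cite{Ja} and van den Berg and Conijn \cite{BC} use the interiors of open circuits in the plane for this purpose, and Madras \cite{Ma} uses patterns of bounded size to prove ratio limit theorems. Here there are no separating circuits, and the pieces must have all sizes up to a small multiple of $n$.

Our second aim is the invariance principle at exact mass, Theorem \ref{main}. It holds for sufficiently spread-out models in every dimension $d>6$, and for the nearest-neighbour model in high dimension. Along the way we find the asymptotics of $\p(|\C|=n)$ and of its increments.

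Section 2 contains the definitions and the estimates on intrinsic spheres. Section 3 recalls the continuous objects and the result of \cite{BH}. The forest is constructed in Section 4, and the invariance principle is proved in Section 5.

\section{Clusters and their spheres}

Let $G$ be $\Z^d$ with either the nearest-neighbour edges, or the edges joining points whose $\ell^\infty$ distance is at most a given range (the spread-out model). Let $\Delta$ be its degree and $o$ the origin. Under $\p$, the edges are open independently with the critical probability $p\in(0,1)$. We always assume the triangle condition
\[\sum_{x,y}\p(o\leftrightarrow x)\,\p(x\leftrightarrow y)\,\p(y\leftrightarrow o)<\infty .\]
It holds for sufficiently spread-out models when $d>6$ \cite{HS90}, and for the nearest-neighbour model when $d\ge11$ \cite{FH}. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $G$, and on the integers $j,k$ when these are present.

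The intrinsic distance $d_\C$ is the graph distance along open edges. Let $B_r$ and $S_r$ be the intrinsic ball and sphere of radius $r$ about $o$. The vertices of $S_r$ are said to be at level $r$. Put
\[Z_r=|S_r|,\qquad M(r,s]=\sum_{r<i\le s}Z_i .\]
We use three known consequences of the triangle condition. The first is due to Barsky and Aizenman \cite{BA}, and the other two to Kozma and Nachmias \cite{KN}. For all integers $n,t\ge1$,
\begin{gather}
\p(|\C|\ge n)\le Cn^{-1/2},\label{tail}\\
\e|B_t|\le Ct,\label{ball}\\
\p_{G'}(\text{some vertex is at intrinsic distance $t$ from $v$})\le C/t .\label{arm}
\end{gather}
In (\ref{arm}), $\p_{G'}$ is percolation with parameter $p$ on an arbitrary subgraph $G'$ of $G$, and $v$ is any vertex of $G'$. By (\ref{tail}), all clusters are almost surely finite.

Let $\F_r$ be the $\sigma$-field generated by $B_r$ and by the states of the edges with an endpoint in $B_{r-1}$; it is trivial for $r=0$. Given $\F_r$, the other edges are independent and open with probability $p$.

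\begin{lemma}\label{moments}
There are constants $\lambda_0,C_1>0$ with the following property. Let $r\ge0$, $t\ge1$, $U=M(r,r+t]/t^2$ and $z=Z_r/t$. For $0\le\lambda\le\lambda_0$,
\begin{equation}\label{mgf}
\e(e^{\lambda U}\mid\F_r)\le e^{C_1\lambda z},\qquad
\e(U^2e^{\lambda U}\mid\F_r)\le C(z+z^2)e^{C_1\lambda z}.
\end{equation}
Moreover $\e|B_t|^2\le Ct^3$, and $\p(|B_t|\ge ut^2)\le Ct^{-1}e^{-\lambda_0u}$ for $u\ge1$.
\end{lemma}

\begin{proof}
Any $q$ vertices of $B_t$ are joined to $o$ by a tree of geodesics, each segment of which has length at most $t$. The tree-graph argument of \cite{AN} therefore gives $\e|B_t|^q\le(2q-3)!!\,(\e|B_t|)^{2q-1}$. By (\ref{ball}), the variable $\xi=|B_t|/t^2$ satisfies $\e\xi^q\le q!\,C^q/t$ for $q\ge1$. Hence, for $\lambda_0$ small and $0\le\lambda\le\lambda_0$,
\begin{equation}\label{xi}
\e e^{\lambda\xi}\le1+C_1\lambda/t,\qquad \e\big((\xi+\xi^2)e^{\lambda\xi}\big)\le C/t .
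\end{equation}
The last two assertions follow, the second by Markov's inequality applied to $e^{\lambda_0\xi}-1$.

The vertices at levels in $(r,r+t]$ are covered by disjoint open trees of depth at most $t$, rooted at the vertices of $S_r$ and avoiding $B_{r-1}$. Expand $U^q$ as a sum over $q$ vertices and over the roots of their trees. Given $\F_r$, apply the BK inequality \cite{BK} to the connections from distinct roots. This gives $\e(U^q\mid\F_r)\le\e(\xi_1+\dots+\xi_m)^q$ with $m=Z_r$, where the $\xi_i$ are independent copies of $\xi$. The comparison extends to power series with nonnegative coefficients, and (\ref{mgf}) follows from (\ref{xi}).
\end{proof}

The next lemma says that a large cluster is not too tall, and that its mass is not concentrated on a few consecutive levels. Fix an integer $K\ge2$, to be chosen in Section 4. Given integers $n,\ell\ge1$, we write throughout
\[N=n/\ell^2,\qquad L=K\ell,\qquad H=\lceil\ell N^{3/4}\rceil .\]
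We also fix $a\in(0,1/20]$ such that $2^{40a}\le1+1/(8C_1)$. The cluster is called \emph{regular} if
\[Z_H=0\qquad\text{and}\qquad M(r,r+L]\le2nN^{-3a}\quad\text{for all }r\ge0 .\]
The words ``for $N$ large'' refer to a threshold that depends only on $G$ and $K$.

\begin{lemma}\label{regular}
For $N$ large, $\p(|\C|\le nN^a,\ \C\text{ is not regular})\le\ell^{-1}e^{-N^a}$.
\end{lemma}

\begin{proof}
The height is controlled by the thin level argument of \cite{NP}. Put $s=nN^a$. We may assume $s\ge H$, since otherwise $|\C|\le s$ forces $Z_H=0$. Call a level $r$ thin if $0<Z_r\le4s/H$. By (\ref{arm}), there is a positive integer $t\le Cs/H$ such that $\p(Z_{r+t}>0\mid\F_r)\le1/2$ whenever $r$ is thin. Let $\nu_1$ be the first thin level in $[H/2,\infty)$, and $\nu_{i+1}$ the first one in $[\nu_i+t,\infty)$. Then $\p(\nu_i<\infty)\le CH^{-1}2^{-i}$. If $Z_H>0$ and $|\C|\le s$, at least $H/4$ levels in $[H/2,H]$ are thin, so at least $H/(4t)$ of the $\nu_i$ are finite. Thus
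\begin{equation}\label{height}
\p(Z_H>0,\ |\C|\le s)\le CH^{-1}e^{-cH^2/s}\le C\ell^{-1}e^{-cN^{1/2-a}} .
\end{equation}

Now put $u=N^{1/4}$, $i_0=\lfloor\frac18\log_2N\rfloor$ and $t_*=2^{i_0}L$. Since $ut_*^2\le K^2nN^{-1/2}$, we have $8ut_*^2\le nN^{-3a}$ for $N$ large. Consider the inequalities
\begin{align}
|B_{2t_*}|&\le4ut_*^2,\label{start}\\
M(b-t,b]&\le4C_1M(b-2t,b-t]+4ut^2,\label{doubling}
\end{align}
where $b$ runs over the multiples of $L$ in $(2t_*,H+L]$, and $t=2^iL$ with $0\le i<i_0$. By Lemma \ref{moments}, (\ref{start}) fails with probability at most $C\ell^{-1}e^{-\lambda_0u}$.

Suppose that (\ref{doubling}) fails for a pair $(b,t)$. At least half of the levels $r\in(b-2t,b-t]$ satisfy $tZ_r\le2M(b-2t,b-t]$, and for each of them
\[M(r,r+2t]>2C_1tZ_r+4ut^2 .\]
For a given $r$ in this interval, (\ref{mgf}) and (\ref{arm}) bound the probability of the last event by $\p(Z_r>0)e^{-\lambda_0u}\le C\ell^{-1}e^{-\lambda_0u}$. By Markov's inequality, (\ref{doubling}) fails for $(b,t)$ with at most twice this probability. For $N$ large there are at most $N$ pairs $(b,t)$.

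It remains to check that $\C$ is regular when $Z_H=0$, $|\C|\le s$, and (\ref{start}) and (\ref{doubling}) hold. Otherwise $M(b-L,b]>nN^{-3a}$ for some positive multiple $b$ of $L$, and necessarily $b\in(2t_*,H+L]$. Let $m_i=M(b-2^iL,b]$. By (\ref{doubling}),
\[m_i\le4C_1(m_{i+1}-m_i)+m_i/2,\qquad 0\le i<i_0 .\]
Hence $m_{i+1}\ge(1+1/(8C_1))m_i$, and $|\C|\ge m_{i_0}\ge cN^{5a}\cdot nN^{-3a}$. This exceeds $s$ for $N$ large, a contradiction.
\end{proof}

We end this section with the observables to which our smoothing result applies.

\begin{defi}\label{adm}
For $y_0,\dots,y_m\in\C$, the backbone $[y_0,\dots,y_m]$ is the subgraph of $G$ formed by the $y_i$ and all open self-avoiding paths between two of them, marked by the sequence $(y_0,\dots,y_m)$. For $x=(x_1,\dots,x_k)\in\C^k$, a $k$-point functional is a quantity of the form
\[\Phi(x)=f([o,x])\prod_{y\in\C}g([o,x,y]),\]
where $f$ and $g$ are arbitrary functions with values in $[0,1]$. We write $\Phi$ for $\Phi(X_1,\dots,X_k)$, where, given the configuration, the $X_i$ are independent and uniform in $\C$.
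\end{defi}

A backbone determines the positions of its marked points and their mutual intrinsic distances. So $f$ can be any $[0,1]$-valued function of these data. The product over $y$ allows us to require that every vertex of $\C$ be close to one of the $x_i$. A $k$-point functional is also a $k'$-point functional for every $k'\ge k$.

\section{Spatial real trees}

A \emph{spatial space} $\Y=(Y,d_Y,o_Y,\mu_Y,\varphi_Y)$ is a compact metric space with a root, a finite Borel measure and a continuous map $\varphi_Y:Y\to\R^d$. As in \cite{BCK}, set
\[d_{\rm sp}(\Y,\Y')=\inf\Big\{d_P(\mu_Y,\mu_{Y'})+\sup_{(y,y')\in\mathcal R}\big(d_E(y,y')+|\varphi_Y(y)-\varphi_{Y'}(y')|\big)\Big\}.\]
The infimum is over isometric embeddings of $Y$ and $Y'$ into a metric space $(E,d_E)$, and over correspondences $\mathcal R$ between $Y$ and $Y'$ that contain the pair of roots. Here $d_P$ is the Prokhorov distance on $E$. This is the Gromov--Hausdorff--Prokhorov topology, extended to keep track of the map into $\R^d$. We write $\Rightarrow$ for convergence in law.

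Let $(\mathcal T,d_{\mathcal T},o_{\mathcal T},\mu)$ be the continuum random tree, that is, the real tree coded by twice a normalized Brownian excursion. Its mass measure $\mu$ is a probability measure with full support. Given the tree, let $\varphi:\mathcal T\to\R^d$ be the continuous centred Gaussian process which vanishes at the root, and whose coordinates are independent with increments of variance $d_{\mathcal T}$. The image $\varphi_*\mu$ is ISE, up to the choice of a unit of length. For $m>0$, the Brownian spatial tree of mass $m$ is
\[\X^{(m)}=(\mathcal T,\ m^{1/2}d_{\mathcal T},\ o_{\mathcal T},\ m\mu,\ m^{1/4}\varphi).\]
By Brownian scaling, the spatial tree under It\^o's measure conditioned to have mass at least $1$ has the law of $\X^{(\mathfrak m)}$. Here $\mathfrak m$ is independent of $\X^{(1)}$, and $\p(\mathfrak m>x)=x^{-1/2}$ for $x\ge1$.

Given constants $\sigma,\tau>0$, the rescaled cluster is the spatial space
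\[\X_n=\Big(\C,\ \sigma n^{-1/2}d_\C,\ o,\ \frac1n\sum_{x\in\C}\delta_x,\ x\mapsto\tau n^{-1/4}x\Big).\]
We shall use the following result without reproving it.

\begin{theorem}[\cite{HS1,BH}]\label{known}
Consider a sufficiently spread-out model with $d>6$, or the nearest-neighbour model with $d$ large enough. There are constants $A,\sigma,\tau>0$ such that, as $n\to\infty$,
\begin{itemize}
\item[$(1)$] $\p(|\C|\ge n)\sim An^{-1/2}$,
\item[$(2)$] under $\p(\,\cdot\mid|\C|\ge n)$, we have $\X_n\Rightarrow\X^{(\mathfrak m)}$.
\end{itemize}
\end{theorem}

Part (1) follows from the asymptotics of the magnetization given by Theorem 1.1 of \cite{HS1}, and Karamata's Tauberian theorem. Part (2) is the scaling limit theorem of \cite{BH}, written with the conditioning on the mass. Theorem \ref{known} is not needed before Section 5.

\section{Construction of a forest inside the cluster}

For a sequence $q$, write $\nabla q(n)=q(n+1)-q(n)$. The main result of this section is the following.

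\begin{theorem}\label{smooth}
Assume the triangle condition, and let $j,k\ge0$. There is a constant $C$ such that, for every $k$-point functional $\Phi$, the sequence
\[q_\Phi(n)=\e\big(\Phi\,\ind_{\{|\C|=n\}}\big)\]
satisfies $|\nabla^jq_\Phi(n)|\le Cn^{-3/2-j}$ for all $n\ge1$.
\end{theorem}

The constant does not depend on $\Phi$, so this is an estimate in total variation. To prove it, we bound the Fourier transform of the mass at a frequency of order $\ell^{-2}$, using pieces of mass of order $\ell^2$. Let $I_1=\{1\}$. For $\ell\ge2$, let $I_\ell$ be the set of integers in $[\ell^2/K^2,K^2\ell^2]$.

\begin{defi}
Fix $\ell\ge1$. Let $e$ be an open edge from $S_r$ to $S_{r+1}$ whose removal disconnects $\C$, and let $D$ be the resulting component that does not contain $o$. We call $D$ a twig at level $r$, with stalk $e$, if
\begin{equation}\label{twig}
\begin{gathered}
|D|\in I_\ell,\qquad\text{the intrinsic diameter of $D$ is at most }L-2,\\
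\text{and at most $K^4$ edges of $G$ join $D$ to }S_r .
\end{gathered}
\end{equation}
The number of twigs at level $r$ is denoted by $T_r$. For a set $\Lambda$ of levels, we put $T_\Lambda=\sum_{r\in\Lambda}T_r$.
\end{defi}

The twigs at level $r$ are disjoint, and they lie in the levels $r+1,\dots,r+L-1$. Consequently $T_r$ is $\F_{r+L}$-measurable, and
\begin{equation}\label{Tbound}
T_r\le K^2\ell^{-2}M(r,r+L].
\end{equation}
The first step shows that a sphere which is expected to produce much mass is also expected to produce twigs. It uses only upper bounds, which remain valid whatever has been explored.

\begin{lemma}\label{onelevel}
If $K$ is large enough, there is a constant $K_1$ such that for all $\ell\ge1$ and $r\ge0$,
\[\e(M(r,r+\ell]\mid\F_r)\le\tfrac18\ell Z_r+K_1\ell^2\,\e(T_r\mid\F_r).\]
\end{lemma}

\begin{proof}
We take $K^4\ge\Delta$ and work conditionally on $\F_r$. Suppose first that $\ell=1$. Each neighbour of $S_r$ outside $B_r$ forms a twig with probability at least $p(1-p)^\Delta$. The number of these neighbours is at least $Z_{r+1}$, and the claim follows.

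Let now $\ell\ge2$. Let $G_r$ be the subgraph induced on the complement of $B_r$, and let $\mathcal A$ be the set of edges from $S_r$ to $G_r$. Then $|\mathcal A|\le\Delta Z_r$. For $e\in\mathcal A$, let $D_e$ be the cluster in $G_r$ of the outer endpoint of $e$. Let $\beta_e$ be the number of vertices of $D_e$ within intrinsic distance $\ell$ of this endpoint, the distance being measured in $D_e$. Every vertex at a level in $(r,r+\ell]$ is counted by some $\beta_e$. We sort these vertices according to their cluster $D$ in $G_r$.

(i) Clusters with $|D|<\ell^2/K^2$. By (\ref{tail}), their expected contribution is at most
\[|\mathcal A|\,\e\min(|\C|,\ell^2/K^2)\le C|\mathcal A|\ell/K .\]

(ii) Clusters with $|D|>L^2$ or with diameter larger than $L-2$. By (\ref{tail}) and (\ref{arm}), $D_e$ is of this kind with probability at most $C/L$. Also $\e\beta_e^2\le C\ell^3$ by Lemma \ref{moments}. By the Cauchy--Schwarz inequality, the expected contribution is at most $C|\mathcal A|\ell K^{-1/2}$.

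(iii) Clusters with $|D|\in I_\ell$ that meet more than $K^4$ edges of $\mathcal A$. Their number is at most $K^{-4}\#\{e:|D_e|\ge\ell^2/K^2\}$, whose mean is at most $C|\mathcal A|K^{-3}/\ell$. Each has at most $K^2\ell^2$ vertices, so the expected contribution is at most $C|\mathcal A|\ell/K$.

(iv) Clusters that meet $\mathcal A$ and satisfy (\ref{twig}). Each contributes at most $K^2\ell^2$. Such a cluster is a twig as soon as exactly one of its edges in $\mathcal A$ is open. Given the configuration on $G_r$, this has probability at least $p(1-p)^{K^4}$. So the expected contribution is at most $K_1\ell^2\,\e(T_r\mid\F_r)$, where $K_1=K^2p^{-1}(1-p)^{-K^4}$.

For $K$ large, the first three contributions add up to at most $\ell Z_r/8$.
\end{proof}

The constant $K$ is now fixed. At a single level, the twigs might all be absorbed by one large subcluster. Summing over many levels makes their absence very unlikely.

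\begin{lemma}\label{many}
For $N$ large, there is a random set $\Lambda$ of at most $N^{3/4}$ levels, independent of the percolation, any two of which differ by at least $L$, such that
\[\p\big(nN^{-a}\le|\C|\le nN^a,\ T_\Lambda\le cN^{1-a}\big)\le3\ell^{-1}e^{-N^a}.\]
\end{lemma}

\begin{proof}
Put $z_r=Z_r/\ell$ and $z_*=4N^{1-3a}$, and call level $r$ narrow if $z_r\le z_*$. Let
\[W_r=\ell^{-2}M(r,r+\ell]-K_1T_r,\qquad W'_r=(W_r-z_r/4)\,\ind_{\{r\text{ is narrow}\}} .\]
Lemma \ref{onelevel} gives $\e(W_r\mid\F_r)\le z_r/8$, and (\ref{Tbound}) gives $|W_r|\le CL^{-2}M(r,r+L]$. From $e^x\le1+x+x^2e^{|x|}$ and (\ref{mgf}), we get for small $\lambda>0$
\[\e(e^{\lambda W_r}\mid\F_r)\le1+\lambda z_r/8+C\lambda^2(z_r+z_r^2)e^{C\lambda z_r}.\]
Take $\lambda=c/z_*$ with $c$ small. At a narrow level the right side is then at most $e^{\lambda z_r/4}$, so $\e(e^{\lambda W'_r}\mid\F_r)\le1$.

The variable $W'_r$ is $\F_{r+L}$-measurable, and it vanishes when $Z_r=0$. Sum $W'_r$ over the $r\ge L$ in one residue class modulo $L$. By successive conditioning and Fatou's lemma, the exponential of $\lambda$ times this sum has conditional mean at most $1$ given $\F_L$. Averaging over the $L$ classes and using convexity,
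\[\e\Big(\exp\Big(\frac\lambda L\sum_{r\ge L}W'_r\Big)\,\Big|\,\F_L\Big)\le1 .\]
Since $\p(Z_L>0)\le C/\ell$, it follows that
\begin{equation}\label{dev}
\p\Big(\sum_{r\ge L}W'_r\ge\tfrac1{16}\ell N^{1-a}\Big)\le C\ell^{-1}e^{-cN^{2a}} .
\end{equation}

Suppose that $\C$ is regular, that $|\C|\ge nN^{-a}$, and that the event in (\ref{dev}) fails. A level which is not narrow has more than $4nN^{-3a}/\ell$ vertices. By regularity, at least half of any $\ell$ consecutive positive levels are therefore narrow. So each vertex outside $B_{2L}$ is counted in $M(r,r+\ell]$ for at least $\ell/2$ narrow levels $r\ge L$. Regularity also gives $|B_{2L}|\le|\C|/4$ for $N$ large. Finally $\sum_rz_r=|\C|/\ell$. Hence
\[\frac{\ell N^{1-a}}{16}>\sum_{r\ge L}W'_r\ge\frac{3|\C|}{8\ell}-\frac{|\C|}{4\ell}-K_1\sum_rT_r\ge\frac{\ell N^{1-a}}8-K_1\sum_rT_r .\]
Using (\ref{Tbound}) and regularity once more, we obtain
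\begin{equation}\label{total}
\sum_{r<H}T_r\ge c\,\ell N^{1-a},\qquad\max_rT_r\le CN^{1-3a}.
\end{equation}

We now choose $\Lambda$. For $i\ge0$, let $r_i$ be uniform on the integers of $[iL,(i+1)L)$ and let $\varepsilon_i$ be a fair bit, all these variables being independent. Set
\[\Lambda=\{r_i:\ iL<H,\ \varepsilon_i=1,\ \varepsilon_{i+1}=0\}.\]
This set has the required spacing and cardinality. Given the percolation, the terms $\varepsilon_i(1-\varepsilon_{i+1})T_{r_i}$ with $i$ of a fixed parity are independent. Under (\ref{total}) they are bounded by $CN^{1-3a}$, and for one of the two parities their sum has mean at least $2cN^{1-a}$. By Chernoff's bound, $T_\Lambda\le cN^{1-a}$ then has conditional probability at most $e^{-cN^{2a}}$. Since $\p(|\C|\ge nN^{-a})\le C/\ell$, the lemma follows from this bound, (\ref{dev}) and Lemma \ref{regular}.
\end{proof}

The twigs at the levels of $\Lambda$ form the forest we were looking for. The next lemma expresses their independence.

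\begin{lemma}\label{fourier}
Let $\kappa>0$ and $J\ge1$. Let $\Lambda$ be a deterministic set of at most $J$ levels, any two of which differ by at least $L$. Suppose that $1-\cos(\theta s)\ge\kappa$ for all $s\in I_\ell$. Then for every $k$-point functional $\Phi$,
\[\Big|\e\big(\Phi\,|\C|^ke^{(i\theta-1/n)|\C|}\big)\Big|\le C\,\e\big(|\C|^ke^{-|\C|/n}e^{-cT_\Lambda/J}\big),\]
where $c$ and $C$ may also depend on $\kappa$.
\end{lemma}

\begin{proof}
Fix $x\in(\Z^d)^k$ and let $\Omega_x$ be the event that all the $x_i$ belong to $\C$. On $\Omega_x$, call a twig \emph{free} if its level is in $\Lambda$ and it contains no $x_i$. Let $\Omega_x^0\subset\Omega_x$ be the event that there is no free twig.

Let $\omega\in\Omega_x^0$. A \emph{port} of a cluster $D\ne\C$ of $\omega$ is an edge from $D$ to a sphere $S_r$, $r\in\Lambda$, such that (\ref{twig}) holds for $D$ and $r$. Each cluster has at most $K^4J$ ports. Let $\mathcal S(\omega)$ be the family of the sets of ports that contain at most one port of each cluster.

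We claim that $(\omega,\Sigma)\mapsto\omega\cup\Sigma$, where the edges of $\Sigma$ are opened, is a bijection from $\{(\omega,\Sigma):\omega\in\Omega_x^0,\ \Sigma\in\mathcal S(\omega)\}$ onto $\Omega_x$. We also claim that $\Sigma$ is the set of stalks of the free twigs of $\omega\cup\Sigma$.

To see this, note that attaching or detaching a piece by a single edge does not change the levels of the other vertices. By the spacing of $\Lambda$, a piece which satisfies (\ref{twig}) and is attached at a level of $\Lambda$ contains no vertex whose level is in $\Lambda$. Thus these operations leave the spheres $S_r$, $r\in\Lambda$, unchanged. In particular, every edge of $\Sigma$ is the stalk of a free twig of $\omega\cup\Sigma$. Next, the pieces concerned all hang from these spheres, so none of them hangs from a free twig. Hence free twigs are disjoint, and attaching or detaching some of them neither creates nor destroys any other free twig. So $\omega\cup\Sigma$ has no other free twig. Conversely, closing all the stalks of free twigs in a configuration of $\Omega_x$ gives a configuration $\omega\in\Omega_x^0$, and these stalks form an element of $\mathcal S(\omega)$. This proves both claims.

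Summing over the countably many possible sets $\Sigma$, we get for every bounded measurable function $h$
\begin{equation}\label{fibre}
\e(\ind_{\Omega_x}h)=\e\Big(\ind_{\Omega_x^0}(\omega)\sum_{\Sigma\in\mathcal S(\omega)}\Big(\frac p{1-p}\Big)^{|\Sigma|}h(\omega\cup\Sigma)\Big).
\end{equation}
A self-avoiding path cannot enter a twig unless one of its endpoints lies there. Therefore
\[\Phi(x)(\omega\cup\Sigma)=\Phi(x)(\omega)\prod_{e\in\Sigma}\gamma_e ,\]
where $\gamma_e\in[0,1]$ is the product of $g([o,x,y])$ over the vertices $y$ attached by $e$, computed in $\omega\cup\{e\}$. For a cluster $D$ which has a port, put
\[w_D=\frac p{1-p}\,e^{-|D|/n}\sum_{e\text{ port of }D}\gamma_e ,\]
so that $0\le w_D\le CJ$. Then (\ref{fibre}) yields
\begin{equation}\label{product}
\e\big(\ind_{\Omega_x}\Phi(x)e^{(i\theta-1/n)|\C|}\big)
=\e\Big(\ind_{\Omega_x^0}\Phi(x)e^{(i\theta-1/n)|\C|}\prod_D\big(1+w_De^{i\theta|D|}\big)\Big).
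\end{equation}
Since $|1+we^{i\alpha}|^2=(1+w)^2-2w(1-\cos\alpha)$, we have
\[\big|1+w_De^{i\theta|D|}\big|\le1+w_D-\frac{\kappa w_D}{1+w_D}\le1+w_De^{-c/J}.\]
Insert this in (\ref{product}) and read (\ref{fibre}) from right to left. Each free twig now carries a factor $e^{-c/J}$, and there are at least $T_\Lambda-k$ free twigs. So the modulus of (\ref{product}) is at most
\[e^{ck}\,\e\big(\ind_{\Omega_x}e^{-|\C|/n}e^{-cT_\Lambda/J}\big).\]
It remains to sum over $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
By increasing $k$, we may assume that $a(k-1/2)\ge j+2$. Fix $n$, and let
\[Q(s)=s^ke^{-s/n}q_\Phi(s),\qquad
\widehat Q(\theta)=\sum_{s\ge1}Q(s)e^{i\theta s}=\e\big(\Phi\,|\C|^ke^{(i\theta-1/n)|\C|}\big).\]
We first show that
\begin{equation}\label{decay}
|\widehat Q(\theta)|\le Cn^{k-1/2}(1+n|\theta|)^{-j-2},\qquad|\theta|\le\pi .
\end{equation}
By (\ref{tail}), $\e(|\C|^ke^{-|\C|/n})\le Cn^{k-1/2}$. So (\ref{decay}) holds when $n|\theta|$ is bounded. Otherwise, choose
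\[\ell=\max\Big(1,\big\lfloor K^{-1}\sqrt{\pi/|\theta|}\big\rfloor\Big).\]
Then $N=n/\ell^2$ lies between two constant multiples of $n|\theta|$, and we may assume that $N$ is large. Moreover $\pi/(4K^4)\le|\theta|s\le\pi$ for every $s\in I_\ell$; this is the reason for the choice $I_1=\{1\}$.

Apply Lemma \ref{fourier} with $J=N^{3/4}$ to the set $\Lambda$ of Lemma \ref{many}, and average over $\Lambda$. Split the expectation according to whether $|\C|<nN^{-a}$, $|\C|>nN^a$, or neither. Using (\ref{tail}) and Lemma \ref{many}, we find
\[|\widehat Q(\theta)|\le C(nN^{-a})^{k-1/2}+Cn^{k-1/2}e^{-N^a/2}
+Cn^k\ell^{-1}\big(e^{-N^a}+e^{-cN^{1/4-a}}\big).\]
Since $\ell^{-1}=n^{-1/2}N^{1/2}$, this proves (\ref{decay}).

By Fourier inversion, for $0\le m\le j$ and $s\ge1$,
\[|\nabla^mQ(s)|\le\frac1{2\pi}\int_{-\pi}^\pi|\theta|^m|\widehat Q(\theta)|\,d\theta\le Cn^{k-3/2-m}.\]
On $[n,n+j]$, the $m$-th differences of $s\mapsto s^{-k}e^{s/n}$ are bounded by $Cn^{-k-m}$. The theorem follows from Leibniz's rule for differences, applied to $q_\Phi(s)=s^{-k}e^{s/n}Q(s)$ at $s=n$.
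\end{proof}

\section{Invariance principles}

We can now fix the mass exactly. In this section we make the following assumption:
\begin{center}
(H)\quad the triangle condition and conclusions (1) and (2) of Theorem \ref{known} hold.
\end{center}
It is satisfied by sufficiently spread-out models in every dimension $d>6$, and by the nearest-neighbour model for $d$ large enough.

\begin{theorem}\label{main}
Assume {\rm(H)}. Under $\p(\,\cdot\mid|\C|=n)$, as $n$ tends to infinity,
\[\X_n\Longrightarrow\X^{(1)} .\]
\end{theorem}

Forgetting the intrinsic distance gives the statement conjectured by Hara and Slade.

\begin{corollary}
Assume {\rm(H)}. Under $\p(\,\cdot\mid|\C|=n)$,
\[\Big(\frac1n\sum_{x\in\C}\delta_{\tau n^{-1/4}x},\ \tau n^{-1/4}\C\Big)\Longrightarrow\big(\varphi_*\mu,\ \varphi(\mathcal T)\big),\]
for the weak topology on measures and the Hausdorff distance on compact subsets of $\R^d$. The limit consists of ISE and its support.
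\end{corollary}

\begin{proof}
The image measure $(\varphi_Y)_*\mu_Y$ and the range $\varphi_Y(Y)$ are continuous functions of $\Y$ for $d_{\rm sp}$.
\end{proof}

The proof of Theorem \ref{main} has three steps. We estimate the probability of the conditioning event. We then compare this conditioning with the conditioning on a short interval of masses. Finally, we approximate a spatial space by a finite sample.

\begin{proposition}\label{local}
Assume {\rm(H)}. As $n\to\infty$,
\[\p(|\C|=n)\sim\frac A2n^{-3/2},\qquad\p(|\C|=n)-\p(|\C|=n+1)\sim\frac{3A}4n^{-5/2}.\]
In particular, $\p(|\C|=n)$ is eventually decreasing.
\end{proposition}

\begin{proof}
Let $q(n)=\p(|\C|=n)$, $\eta\in(0,1)$ and $m=\lfloor\eta n\rfloor$. Theorem \ref{smooth}, with $\Phi=1$ and $j=1,2$, gives
\begin{align*}
\p(n\le|\C|<n+m)&=m\,q(n)+O(m^2n^{-5/2}),\\
q(n+m)-q(n)&=m\,\nabla q(n)+O(m^2n^{-7/2}).
\end{align*}
By the first line and Theorem \ref{known}(1), every limit point of $n^{3/2}q(n)$ equals $A\eta^{-1}(1-(1+\eta)^{-1/2})+O(\eta)$. Letting $\eta\to0$ proves the first assertion. By the second line, every limit point of $n^{5/2}\nabla q(n)$ then equals $\frac A2\eta^{-1}((1+\eta)^{-3/2}-1)+O(\eta)$. This proves the second assertion.
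\end{proof}

Write $\p_n=\p(\,\cdot\mid|\C|=n)$ and $\p_{n,\eta}=\p(\,\cdot\mid n\le|\C|\le(1+\eta)n)$, with expectations $\e_n$ and $\e_{n,\eta}$.

\begin{lemma}\label{window}
For each $k$ there is a constant $C$ such that, for all large $n$, all $\eta\in(0,1)$ and all $k$-point functionals $\Phi$,
\[|\e_n\Phi-\e_{n,\eta}\Phi|\le C\eta .\]
\end{lemma}

\begin{proof}
Let $n\le s\le(1+\eta)n$. By Theorem \ref{smooth}, both $|q_\Phi(s)-q_\Phi(n)|$ and $|q(s)-q(n)|$ are at most $C\eta n^{-3/2}$. We have $0\le q_\Phi\le q$, and $q(s)\ge cn^{-3/2}$ by Proposition \ref{local}. Hence $\e_s\Phi=q_\Phi(s)/q(s)$ is within $C\eta$ of $\e_n\Phi$. Finally, $\e_{n,\eta}\Phi$ is an average of the numbers $\e_s\Phi$.
\end{proof}

Let $\Y$ be a spatial space of mass $1$, and let $X_1,X_2,\dots$ be independent points with law $\mu_Y$. Denote by $\Y[k]$ the subspace $\{o_Y,X_1,\dots,X_k\}$, equipped with the empirical measure of $X_1,\dots,X_k$. Define also
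\[\rho_j(\Y)=\sup_{y\in Y}\ \min_{1\le i\le j}\big(d_Y(y,X_i)+|\varphi_Y(y)-\varphi_Y(X_i)|\big).\]
The following facts are standard.

\begin{lemma}\label{sample}
Consider random spatial spaces of mass $1$.
\begin{itemize}
\item[$(1)$] If $\Y_n\Rightarrow\Y$, then $\Y_n[k]\Rightarrow\Y[k]$ and $\rho_j(\Y_n)\Rightarrow\rho_j(\Y)$ for all $j,k\ge1$.
\item[$(2)$] For $\varepsilon>0$ and $k>j$,
\[\p\big(d_{\rm sp}(\Y,\Y[k])>4\varepsilon\big)\le\p(\rho_j(\Y)>\varepsilon)+\frac1\varepsilon\Big(\frac{2j}k+\frac j{\sqrt{k-j}}\Big).\]
\end{itemize}
\end{lemma}

\begin{proof}
For (1), Skorokhod's representation reduces us to deterministic spaces. Take embeddings and correspondences that nearly achieve $d_{\rm sp}(\Y_n,\Y)$. By Strassen's theorem, the samples can be coupled so that the distance between the $i$-th points tends to $0$ in probability. Since $\varphi_Y$ is uniformly continuous, the distance between their images in $\R^d$ does so too. Both convergences follow.

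For (2), suppose that $\rho_j(\Y)\le\varepsilon$. Assign each point of $Y$ to the first $X_i$, $i\le j$, that achieves the minimum in the definition of $\rho_j$. This divides $Y$ into at most $j$ cells of diameter at most $2\varepsilon$. Let $V$ be the sum over the cells of the absolute difference between $\mu_Y$ and the empirical measure. The Prokhorov distance between these two measures is at most $2\varepsilon+V$. Pair each point with its assigned $X_i$, and each point of $\Y[k]$ with itself. This gives $d_{\rm sp}(\Y,\Y[k])\le3\varepsilon+V$. Given $\Y$ and $X_1,\dots,X_j$, the mean of $V$ is at most $2j/k+j/\sqrt{k-j}$. Markov's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\X=\X^{(1)}$. Let $\Y_n$ be $\X_n$ with its measure normalized to have mass $1$, so that $\Y_n=\X_n$ under $\p_n$. The law of $\mathfrak m$ has no atoms. Hence Theorem \ref{known}(2) shows that, for fixed $\eta\in(0,1)$ and under $\p_{n,\eta}$,
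\begin{equation}\label{soft}
\Y_n\Longrightarrow\Y^\eta=(\mathcal T,\ \mathfrak m_\eta^{1/2}d_{\mathcal T},\ o_{\mathcal T},\ \mu,\ \mathfrak m_\eta^{1/4}\varphi),
\end{equation}
where $\mathfrak m_\eta$ is independent of $\X$ and takes its values in $[1,1+\eta]$.

Let $\Psi$ be a continuous function of spatial spaces with values in $[0,1]$. For each $n$, $\Psi(\Y_n[k])$ is a $k$-point functional, with $g=1$. By Lemma \ref{window}, (\ref{soft}) and Lemma \ref{sample}(1),
\[\limsup_{n\to\infty}\big|\e_n\Psi(\Y_n[k])-\e\Psi(\Y^\eta[k])\big|\le C\eta .\]
We let $\eta\to0$ with $k$ fixed, and obtain
\begin{equation}\label{fdd}
\Y_n[k]\Longrightarrow\X[k]\qquad\text{under }\p_n .
\end{equation}

The indicator of $\{\rho_j(\Y_n)\le\varepsilon\}$ is a $j$-point functional, with $f=1$. Also $\rho_j(\Y^\eta)\le2\rho_j(\X)$. The same three results give
\[\limsup_{n\to\infty}\p_n(\rho_j(\Y_n)>\varepsilon)\le\p(2\rho_j(\X)\ge\varepsilon)+C\eta ,\]
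and we again let $\eta\to0$ with $j$ fixed. Since $\mu$ has full support and $\varphi$ is continuous, $\rho_j(\X)\to0$ almost surely as $j\to\infty$. Now let $k\to\infty$ and then $j\to\infty$ in Lemma \ref{sample}(2). This gives
\[\lim_{k\to\infty}\limsup_{n\to\infty}\p_n\big(d_{\rm sp}(\Y_n,\Y_n[k])>4\varepsilon\big)=0\]
for every $\varepsilon>0$. The same lemma shows that $\X[k]\to\X$ in probability. Together with (\ref{fdd}) and Theorem 3.2 of \cite{Bi}, this proves that $\Y_n\Rightarrow\X$ under $\p_n$.
\end{proof}

\noindent{\bf Remarks}: The last proof uses only one property of the intrinsic distance: its values on marked points are determined by their backbone. The effective resistance has the same property. So whenever the convergence in Theorem \ref{known}(2) holds for the resistance metric, it also holds at exact mass.

Theorem \ref{smooth} uses only the estimates (\ref{tail})--(\ref{arm}), and its proof is valid on any transitive graph of finite degree where they hold. They are used in an essential way in Lemma \ref{onelevel}, and we obtain nothing in dimensions $d\le6$.

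\end{document}
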